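\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{convention}[theorem]{Convention}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\OO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cJ}{\mathcal J}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\NE}{\overline{\operatorname{NE}}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Nlc}{Nlc}
\DeclareMathOperator{\Nklt}{Nklt}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\dv}{div}

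\title[Varieties of globally $F$-regular type]{Log Calabi-Yau structure of varieties of globally $F$-regular type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a normal complex projective variety whose reductions modulo a dense set of primes are globally $F$-regular. We prove that $X$ is of Calabi-Yau type, in every dimension and without assuming that $K_X$ is $\Q$-Cartier. This is a counterpart of the Broustet--Gongyo conjecture in which the Frobenius morphisms replace a polarized endomorphism, and it is predicted by a question of Schwede and Smith. We also show that such an $X$ is of Fano type as soon as it is potentially klt.
\end{abstract}

\subjclass[2020]{14E30, 14G17, 14J45, 13A35}
\maketitle
\tableofcontents

\section{Introduction}

The ground field is $\CC$ unless another one is specified.

A normal projective variety $X$ is of {\it Calabi-Yau type} if it carries an lc pair $(X,\Delta)$ with $K_X+\Delta\sim_\Q0$. It is of {\it Fano type} if it carries a klt pair with $-(K_X+\Delta)$ ample. Broustet and Gongyo \cite{BG17} conjectured that a polarized endomorphism forces Calabi-Yau type. Chang and Zhang \cite{CZ25} proved this for Gorenstein terminal threefolds. After work of Luo and Meng \cite{LM26} on the ramification divisor, Yoshikawa \cite{Y26} proved it whenever $X$ is $\Q$-Gorenstein or of klt type.

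The conjecture has an older arithmetic counterpart. In characteristic $p$ the Frobenius morphism $F$ is $p$-polarized, and the splitting given by the trace in characteristic $0$ becomes a hypothesis. A normal variety is {\it globally $F$-split} if $\OO\to F_*\OO$ splits. It is {\it globally $F$-regular} if, for every effective divisor $D$, some map $\OO\to F^e_*\OO(D)$ splits. A complex variety is of {\it dense globally $F$-regular} (resp.\ {\it $F$-split}) {\it type} if it has a model over a finitely generated subring of $\CC$ whose fibres have this property over a dense set of closed points.

Schwede and Smith proved that these two conditions imply Fano type and Calabi-Yau type in characteristic $p$. They asked whether the conclusions pass to characteristic $0$.

\begin{conjecture}[{cf.~\cite[Question 7.1]{SS10}}]\label{conj}
Let $X$ be a normal projective variety.
\begin{enumerate}
\item If $X$ is of dense globally $F$-regular type, then it is of Fano type.
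\item If $X$ is of dense globally $F$-split type, then it is of Calabi-Yau type.
\end{enumerate}
\end{conjecture}

The boundaries obtained modulo $p$ have denominators depending on $p$, and need not lift. Positive answers are known for Mori dream spaces \cite{GOST15} and for surfaces \cite{GT16,HP15,O17}. Ajit and Apsley \cite{AA26} obtain Fano type under a uniform lower bound on the $F$-signatures of the cone. For general $X$ as in (1), we know of no earlier result that produces even one effective pluri-anticanonical divisor.

Our main result proves Conjecture \ref{conj} (2) for all varieties satisfying the hypothesis of (1).

\begin{theorem}\label{thm:main}
Every normal projective variety $X$ of dense globally $F$-regular type is of Calabi-Yau type. In particular, $H^0(X,-mK_X)\ne0$ for some $m>0$.
\end{theorem}

When $-K_X$ is $\Q$-Cartier and pseudo-effective, the {\it potential log discrepancy} of a divisorial valuation $v$ is
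\[a(v)=A_X(v)-\sigma_v(-K_X);\]
see Convention \ref{conv}. Following Choi and Park \cite{CP16}, we call $X$ {\it potentially lc} if $a\ge0$, and {\it potentially klt} if $\inf_Ea(E)>0$, where $E$ runs over the prime divisors over $X$.

\begin{theorem}\label{thm:fano}
Let $X$ be a $\Q$-Gorenstein normal projective variety of dense globally $F$-regular type. Then $X$ is potentially lc. It is of Fano type if and only if it is potentially klt.
\end{theorem}

The proofs have two parts. The first takes place in characteristic $0$.

\begin{proposition}\label{prop:model}
Let $X$ be a $\Q$-factorial klt projective variety which is potentially lc, and let $\epsilon>0$ be sufficiently small. Then there are a projective birational morphism $Y\to X$ and a reduced divisor $S$ on $Y$ such that:
\begin{enumerate}
\item $S$ contains all exceptional divisors, and $a(E)<\epsilon$ for each component $E$ of $S$;
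\item a $-(K_Y+S)$-MMP ends with an lc pair $(Y',S')$, where $Y'$ is $\Q$-factorial klt and $-(K_{Y'}+S')$ is nef.
\end{enumerate}
\end{proposition}

Nefness is in general lost under reduction modulo $p$. The second part shows that it survives here, and deduces the following.

\begin{proposition}\label{prop:semiample}
Let $(Y,S)$ be a projective lc pair with $Y$ $\Q$-factorial klt and $-(K_Y+S)$ nef. If $Y$ is of dense globally $F$-regular type, then $-(K_Y+S)$ is semiample.
\end{proposition}

\begin{remark}
\mbox{}
\begin{enumerate}
\item We do not prove Conjecture \ref{conj} in full. For (1), it remains to exclude $\inf_Ea(E)=0$. For (2), our semiampleness argument needs $F$-regularity.
\item Two inputs come from recent preprints. They are stated as Theorems \ref{thm:cartier} and \ref{thm:signature}.
\item Several methods are borrowed. Section \ref{sec:nef} uses the cutting technique of Cascini--Tanaka--Xu \cite{CTX15}, and counts Frobenius summands in the spirit of \cite{M22}; compare \cite{EB26} for Fano varieties. Section \ref{sec:small} combines complements with Diophantine approximation, as in \cite{B21,BLX22}. Section \ref{sec:mmp} uses Hacon's stabilization of multiplier ideals \cite{H04}. Residues of discrepancies modulo $\Z$ also appear in recent work on termination with scaling \cite{HW26}; see also \cite{OA26b}. The anticanonical MMP for potentially klt pairs is set up in \cite{CJL26}, where termination is assumed.
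\end{enumerate}
\end{remark}

After the preliminaries of Section \ref{sec:prelim}, Proposition \ref{prop:semiample} is proved in Section \ref{sec:nef}, Proposition \ref{prop:model} in Sections \ref{sec:small}--\ref{sec:mmp}, and the two theorems in Section \ref{sec:proofs}. Appendix \ref{app} contains a lemma on lattice points.

\section{Preliminaries}\label{sec:prelim}

\begin{convention}\label{conv}
\mbox{}
\begin{enumerate}
\item Boundaries are effective $\Q$-divisors. A {\it divisorial valuation} is $c\cdot\ord_E$ with $c\in\Q_{>0}$, and we identify $E$ with $\ord_E$. Log discrepancies are denoted by $A_{X,B}$. Inequalities between such functions are meant on all divisorial valuations.
\item For $D$ pseudo-effective and $H$ ample,
\[\sigma_v(D)=\lim_{t\downarrow0}\inf\{v(G)\mid 0\le G\equiv D+tH\}.\]
\item For a closed subset $V$ of a projective variety $U$, we regard $\NE(V)$ as a closed subcone of $\NE(U)$.
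\item We use \cite{BCHM} freely, as well as the uniform global generation, subadditivity and restriction theorems for multiplier ideals \cite[Chapters 9 and 11]{L04}.
\end{enumerate}
\end{convention}

\subsection{Pairs and complements}
Fix the dimension $n$. By the ACC for lc thresholds and the global ACC \cite[Theorems 1.1 and 1.5]{HMX14}, every sufficiently small rational $\epsilon\in(0,1/4)$ has the following properties, for reduced divisors $S$ in dimension at most $n+1$.
\begin{itemize}
\item[(G1)] If $Y$ is $\Q$-factorial klt and $(Y,(1-2\epsilon)S)$ is lc, then $(Y,S)$ is lc.
\item[(G2)] There is no projective lc pair $(Y,cS)$ with $K_Y+cS\equiv0$, $S\neq0$ and $1-\epsilon\le c<1$.
\end{itemize}
We fix such an $\epsilon$. The next statement is the Birkar--Shokurov Cartier divisor conjecture for the identity contraction.

\begin{theorem}[\cite{OA26a}]\label{thm:cartier}
For each $d$ there is $\delta=\delta(d,\epsilon)>0$ with the following property. Through every closed point $y$ of a $d$-dimensional $\epsilon$-lc pair $(V,B)$ there passes, locally, an effective Cartier divisor $D$ such that $(V,B+\delta D)$ is lc near $y$.
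\end{theorem}

\begin{lemma}\label{lem:member}
Let $X$ be projective and klt, $D$ pseudo-effective and $A$ ample, with $D+A$ a $\Q$-Cartier $\Q$-divisor. For each $\delta>0$ there is an effective $G\sim_\Q D+A$ with $v(G)\le\sigma_v(D)+\delta A_X(v)$ for all $v$.
\end{lemma}

\begin{proof}
Write $D+A=D'+A'$, where $A'$ is an ample $\Q$-divisor and $A-A'$ is ample. Work on a resolution $W$. By uniform global generation there is a fixed effective divisor $P$ such that, for large divisible $m$, the base ideal $\fb$ of $|m(D+A)|$ contains $\cJ(\|mD'\|)\cdot\OO_W(-P)$. By subadditivity, $v(\fb)\le m\sigma_v(D)+v(P)$.

Let $mG$ be the average of many general members of this system. Then $v(G)-v(\fb)/m$ is at most an arbitrarily small multiple of $A_W(v)$. Finally, $v(P)+A_W(v)\le CA_X(v)$ for a constant $C$, because $X$ is klt.
\end{proof}

\begin{lemma}\label{lem:extract}
Let $X$ be $\Q$-factorial klt of dimension $n$, and $(X,\Gamma)$ lc. Let $\cS$ be a finite set of prime divisors over $X$ with $A_{X,\Gamma}<2\epsilon$ on $\cS$.
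\begin{enumerate}
\item There is a projective birational morphism $Y\to X$ from a $\Q$-factorial klt variety, all of whose exceptional divisors belong to $\cS$, with the following property. If $S$ is the sum of the members of $\cS$ lying on $Y$, then $(Y,S)$ is lc, $-(K_Y+S)$ is semiample over $X$, and $A_{Y,S}=0$ on $\cS$.
\item Near any point of $X$ there is an lc pair $(X,B)$ with $A_{X,B}=0$ on $\cS$ and $N_0(K_X+B)\sim0$, where $N_0$ depends only on $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Decrease $\Gamma$ slightly to make it klt, extract $\cS$, and run a $-(K+S)$-MMP over $X$. Every model is of Fano type over $X$, and the crepant transform of $\Gamma$ on it is at least $(1-2\epsilon)S$. Hence $(Y,S)$ is lc by (G1). Log discrepancies for $K+S$ do not increase in this MMP, which gives (1). For (2), apply the boundedness of relative complements \cite[Theorem 1.8]{B19} to $(Y,S)\to X$.
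\end{proof}

Put $b_\cS=A_{Y,S}$ and $\fa_{\cS,m}=\{f\in\OO_X\mid\ord_Ef\ge mA_X(E)\text{ for all }E\in\cS\}$. Relative semiampleness gives
\begin{equation}\label{eq:ideal}
v(\fa_{\cS,m})\ge m\bigl(A_X(v)-b_\cS(v)\bigr),
\end{equation}
with equality for all sufficiently divisible $m$. In particular, $b_\cS$ does not increase when $\cS$ is enlarged.

\subsection{Reduction modulo $p$}
Fix a finitely generated ring $A\subset\CC$ and a dense set of closed points $s\in\Spec A$. Let $k_s$ be an algebraic closure of $k(s)$. Choose an ultrafilter on this set which contains its intersections with all nonempty open subsets. The words {\it almost all} and the symbol $\lim_s$ refer to this ultrafilter. The ultraproduct of the $k_s$ is an algebraically closed field containing $A$, with the cardinality of the continuum. We identify it with $\CC$ over $A$.

Every finite collection of algebraic data over $\CC$ then has reductions over $k_s$ for almost all $s$, denoted by a subscript $s$. They are geometric closed fibres of any model of the data, so all the usual spreading-out statements apply. We often omit the subscript on divisors. By semicontinuity, for almost all $s$, all big classes on a given projective variety stay big.

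Conversely, points, subvarieties of bounded degree, and ideals generated in bounded degree, given for almost all $s$, are the reductions of such an object over $\CC$; see \cite{DS84}. We also use the {\it diagonal argument}: if each of the statements $P_1,P_2,\dots$ holds for almost all $s$, then so does $P_{j(s)}$ for some function $j$ with $\lim_sj(s)=\infty$.

A globally $F$-regular projective variety $X$ over $k_s$ has the following properties; see \cite[Theorem 4.3 and \S\S5--6]{SS10} and \cite[\S2]{GT16}.
\begin{itemize}
\item[(F1)] There is a globally $F$-regular, hence klt, pair $(X,\Delta)$ with $-(K_X+\Delta)$ ample.
\item[(F2)] Birational contractions of $X$ are globally $F$-regular. So is a normal projective birational model $Y\to X$ on which the crepant pullback of $\Delta$ is effective.
\item[(F3)] Nef line bundles on $X$ have no higher cohomology. Section rings of ample line bundles are strongly $F$-regular.
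\end{itemize}

Let $R$ be a $d$-dimensional local or graded domain with residue field $k_s$. Its {\it $F$-signature} $\mathsf s(R)$ is the limit of the free rank of $F^e_*R$ divided by $p^{ed}$. It is positive exactly when $R$ is strongly $F$-regular \cite{AL03}.

\begin{theorem}[{\cite[Theorem 1.2]{AA26}}]\label{thm:signature}
For a complex klt singularity $z\in U$ there is $c>0$ such that $\mathsf s(\OO_{U_s,z_s})\ge c$ for almost all $s$.
\end{theorem}

For effective $\Q$-Cartier divisors $G_s$ on $U_s$, we write $G_s\to\Lambda$ if $G_s$ is numerically equivalent to the reduction of a class $\lambda_s\in\operatorname N^1(U)_\R$ and $\lim_s\lambda_s=\Lambda$.

\begin{lemma}\label{lem:limit}
Let $U$ be normal and projective. If $G_s\to\Lambda$, then $\Lambda$ is pseudo-effective, and $\sigma_E(\Lambda)\le\lim_s\ord_EG_s$ for every prime divisor $E$ over $U$.
\end{lemma}

\begin{proof}
We may assume that $U$ is smooth of dimension $d$ and contains $E$. Subtracting multiples of $E$, we may also assume $\ord_EG_s=0$.

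We have $\lim_s\vol(D_s)=\vol(D)$ for every class $D$, by \cite{J25,K25}. We recall the reason. Semicontinuity gives $\ge$. If $D$ is big and $A$ is the ample part of a Fujita approximation, the Khovanskii--Teissier inequality gives $\vol(D_s)\le(D\cdot A^{d-1})^d/(A^d)^{d-1}$. This bound tends to $\vol(D)$ by the orthogonality theorem \cite{BDPP}. If $D$ is not big, compare it with a larger big class of small volume.

Now let $A$ be any ample $\Q$-divisor and $\mu>0$ small. Multiplying sections by powers of the equation of $G_s$ gives
\[\vol(G_s+A)-\vol(G_s+A-\mu E)\ge A^d-(A-\mu E)^d>0.\]
In the limit, $\vol(\Lambda+A)>\vol(\Lambda+A-\mu E)$. So $\Lambda+A$ is big and $\sigma_E(\Lambda+A)\le\mu$. Let $\mu$ and then $A$ tend to zero.
\end{proof}

\section{Nef divisors modulo $p$; Proof of Proposition \ref{prop:semiample}}\label{sec:nef}

We first prove two lemmas in characteristic $p$. We write $q=p^e$.

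\begin{lemma}\label{lem:bpf}
A nef Cartier divisor $L$ on a globally $F$-regular projective variety $Y$ over $k_s$ is semiample.
\end{lemma}

\begin{proof}
Let $d=\dim Y$. By (F3) and Castelnuovo--Mumford regularity, there is an ample $H$ such that $jL+H$ is globally generated for all $j\ge0$. Let $R$ be the section ring of $H$, and let $r_e(j)$ be the largest rank of a trivial direct summand of $F^e_*\OO(jH)$. Then $\sum_jr_e(j)$ is the free rank of $F^e_*R$. If $r_e(j)\neq0$, both $jH$ and $(1-q)K_Y-jH$ have sections. Hence $0\le j\le Cq$ for a constant $C$.

Suppose that $y$ is a base point of $|kL|$ for $1\le k\le m$. Choose a section $g$ of $qL+H$ with $g(y)\ne0$. Fix $j$ and put
\[\mathcal E_k=F^e_*\OO(kqL+(j+k)H)=\OO(kL)\otimes F^e_*\OO((j+k)H).\]
Multiplication by $g$ identifies the fibres of $\mathcal E_0,\dots,\mathcal E_m$ at $y$. Their dimension is at most $C'q^d$, with $C'$ depending only on $\OO_{Y,y}$.

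Let $\iota_k$ and $\pi_k$ be the inclusion and projection of the summand $\OO(kL)^{\oplus r_e(j+k)}$ of $\mathcal E_k$. For $k<k'$, the entries of $\pi_{k'}g^{k'-k}\iota_k$ are sections of $(k'-k)L$, so they vanish at $y$. Thus the block matrix $(\pi_{k'}\iota_k)$ at $y$ is triangular, with identity blocks on the diagonal. It follows that $\sum_{k=0}^mr_e(j+k)\le C'q^d$.

Sum over $j$ and let $e\to\infty$. We get $(m+1)\mathsf s(R)\le CC'$, which fails for large $m$. So the stable base locus is empty.
\end{proof}

Let $U$ be a normal projective variety over $k_s$. Let $R$ be an {\it exposed} ray of $\NE(U)$, that is, $R=\NE(U)\cap N^\perp$ for a nef $\R$-divisor $N$. By the Nakai--Moishezon criterion for $\R$-divisors, there is a subvariety $Z$ with $N^{\dim Z}\cdot Z=0$. We call a maximal such $Z$ a {\it null component} for $R$.

\begin{lemma}\label{lem:length}
In this situation, $R\subset\NE(Z)$. If a pair $(U,\Theta)$ is strongly $F$-regular at the generic point of $Z$ and $(K_U+\Theta)\cdot R<0$, then $R$ contains a curve $C$ with $-(K_U+\Theta)\cdot C\le2\dim Z$.
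\end{lemma}

\begin{proof}
Let $d=\dim Z$, let $\nu<d$ be the numerical dimension of $N|_Z$, and let $H$ be ample. The nonzero class $\gamma=N^\nu H^{d-1-\nu}\cdot Z\in\NE(Z)$ is $N$-trivial, so it spans $R$.

\textbf{Step 1.} Consider the subvarieties $V\supseteq Z$ for which, for infinitely many $e$, there are line bundles $M_e$ on $U$ and nonzero $\OO_U$-linear maps
\begin{equation}\label{eq:Phi}
\Phi_e\colon F^e_*(M_e|_V)\to\OO_Z,\qquad\liminf_e\frac{M_e\cdot\gamma}{q}\ge-(K_U+\Theta)\cdot\gamma.
\end{equation}
The variety $U$ is one of them. Indeed, let $r\Theta$ be integral and $r(K_U+\Theta)$ Cartier. For a suitable fixed effective Cartier divisor $P$, the line bundle $M_e=\OO(-r\lfloor\frac{q-1}r\rfloor(K_U+\Theta)-P)$ lies in $\OO((1-q)K_U)$. By strong $F$-regularity, the trace $F^e_*M_e\to\OO_U$ is surjective at the generic point of $Z$ for $e\gg0$.

Take $V$ minimal, and suppose $V\ne Z$. Then $N|_V$ is big. Approximating $N-\eta H$ for small $\eta>0$, we find a Cartier divisor $G$ on $U$ with $G\cdot\gamma<0$ and a nonzero section $g$ of $G|_V$. Since $G\cdot\gamma<0$, this section vanishes on $Z$. Hence there is a largest $j<q$ with $\Phi_e(g^j\,\cdot)\ne0$. Replace $\Phi_e$ by this map and $M_e$ by $M_e-jG$. Then \eqref{eq:Phi} still holds, and $\Phi_e$ factors through the zero scheme of $g$.

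Let $V_i$ be the reduced components of this scheme. A fixed power of $\prod I_{V_i}$ vanishes on it. Multiply by generators of the $I_{V_i}$, twisted by a fixed ample bundle, keeping the map nonzero. After a number of steps independent of $e$, we get a nonzero map factoring through some $V_i$, which must contain $Z$. This changes $M_e$ by a bounded amount and contradicts minimality. So $V=Z$.

Multiplying also by a fixed section of a twist of the conductor, we obtain maps as in \eqref{eq:Phi} on the normalization $\widetilde Z$. By duality, $(1-q)K_{\widetilde Z}-M_e$ is then effective. Therefore $K_{\widetilde Z}\cdot\gamma\le(K_U+\Theta)\cdot\gamma<0$.

\textbf{Step 2.} Fix $k>0$. Apply the Miyaoka--Mori theorem \cite[II.5.8]{K96} on $\widetilde Z$, with the nef divisor $H+kN$, to complete intersection curves whose classes approximate multiples of $(N+\eta H)^{d-1}$. Let $\eta\to0$. Curves of bounded degree have finitely many classes, so we obtain a rational curve $C$ with
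\[(H+kN)\cdot C\le 2d\,\frac{H\cdot\gamma}{-(K_U+\Theta)\cdot\gamma}.\]
For large $k$ the same finiteness forces $N\cdot C=0$. Then $C\in R$, and the inequality is the required bound.
\end{proof}

Now let $U$ be a projective variety over $\CC$, and let $R_s$ be extremal rays of $\NE(U_s)$. A closed subset $V\subset U$ {\it carries} $R$ if $R_s\subset\NE(V_s)$ for almost all $s$. By extremality, a finite union carries $R$ only if one of its members does.

\begin{lemma}\label{lem:mult}
Let $U$ be klt, let $Z_s\subset U_s$ be arbitrary subvarieties, and let $G_s\to\Lambda$. Suppose that, for almost all $s$, the pair $(U_s,G_s)$ is not strongly $F$-regular at the generic point of $Z_s$. Then there is a prime divisor $E$ over $U$ such that $\lim_s\ord_EG_s>0$ and the center of $E_s$ contains $Z_s$ for almost all $s$.
\end{lemma}

\begin{proof}
Let $d=\dim U$ and let $\pi\colon W\to U$ be a resolution. For $z\in U_s$, let $m_s(z)$ be the largest multiplicity of $\pi^*G_s$ at a point over $z$. Choose a closed point $z_s\in Z_s$ minimizing $m_s$. These points define a point $z\in U(\CC)$.

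We claim that $\mu=\lim_sm_s(z_s)$ is positive. Write $rG_s=\dv g$ in $O=\OO_{U_s,z_s}$. Suppose that $O\to F^e_*O$, $1\mapsto g^j$, does not split. Then the free rank of $F^e_*O$ is at most
\[\ell\bigl(O/(g^j,\fm^{[q]})\bigr)\le j\bigl(e(O/g)+o(1)\bigr)q^{d-1},\]
where $e(O/g)$ is the multiplicity. So the $F$-pure threshold of $g$ is at least $\mathsf s(O)/e(O/g)$. By hypothesis it is at most $1/r$.

On the other hand, $e(O/g)$ is a fixed linear combination of the orders of $g$ along the Rees divisors of $\fm_z$. These divisors are obtained from $W$ by fixed sequences of blow-ups. Hence $e(O/g)\le Cr\,m_s(z_s)$, with $C$ independent of $s$. The claim now follows from Theorem \ref{thm:signature}.

Fix $k>d/\mu$. The test ideals $\tau(k\pi^*G_s)$ on $W_s$ are globally generated after twisting by a fixed line bundle \cite{M13}. They are therefore the reductions of an ideal $\tau$ on $W$. The zero locus of $\tau_s$ contains all points where $\pi^*G_s$ has multiplicity at least $d/k$, and the multiplicity is at least $1/k$ along it. So some component $T$ of the zero locus of $\tau$ satisfies $Z_s\subset\pi(T)_s$ for almost all $s$. Blowing up the generic point of $T$ gives $E$.
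\end{proof}

\begin{proposition}\label{prop:nef}
Let $(Y,S)$ be a projective lc pair with $Y$ $\Q$-factorial klt and $D=-(K_Y+S)$ nef. Then $D_s$ is nef for almost all $s$.
\end{proposition}

\begin{proof}
A {\it bad datum} consists of a $\Q$-factorial klt projective variety $U$, a nef Cartier divisor $L$, a class $\Lambda\in\operatorname N^1(U)_\R$ and, for almost all $s$:
\begin{itemize}
\item effective divisors $\Delta_s\to\Lambda$, with $(U_s,\Delta_s)$ lc outside a closed set $B_s$;
\item extremal rays $R_s\not\subset\NE(B_s)$ with $L\cdot R_s<0$ and $(K_U+\Lambda)\cdot R_s<0$.
\end{itemize}
If the proposition fails, there is a bad datum with $U=Y$, $L$ a multiple of $D$, $\Lambda=S+2D$ and $B_s=\emptyset$. Indeed, add to $S$ general members of ample classes tending to $2D$, and use the diagonal argument. Take a bad datum with $d=\dim U$ minimal.

\textbf{Step 1.} The conditions on $R_s$ are open, and exposed rays are dense among extremal rays by Straszewicz's theorem. So we may assume that $R_s$ is exposed, with a null component $Z_s$. By Lemma \ref{lem:limit}, $\Lambda$ is pseudo-effective and
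\begin{equation}\label{eq:plc}
\sigma_E(\Lambda)\le A_U(E)\quad\text{whenever the center of $E$ carries $R$.}
\end{equation}
We make no further use of $\Delta_s$ and $B_s$. If $\Lambda\cdot R_s\ge0$ for almost all $s$, replace $\Lambda$ by $0$. Thus we may assume $\Lambda\cdot R_s\le0$. Put $\Lambda_1=\Lambda+L$. It also satisfies \eqref{eq:plc}, and
\[\bigl(K_U+(2d+2)\Lambda_1-(2d+1)L\bigr)\cdot R_s<0.\]

Choose effective divisors $G_s\to(2d+2)\Lambda_1$ so close to this class that $(K_U+G_s-(2d+1)L)\cdot R_s<0$. Any curve $C\in R_s$ has $L\cdot C\le-1$, and so $-(K_U+G_s)\cdot C>2d$. By Lemma \ref{lem:length}, $(U_s,G_s)$ is not strongly $F$-regular at the generic point of $Z_s$. Lemmas \ref{lem:mult} and \ref{lem:limit} now give $\mu>0$ and a divisor $E$ whose center carries $R$, such that $\Lambda_1-\mu E$ is pseudo-effective on a resolution.

\textbf{Step 2.} Fix a small rational $\delta>0$, and an ample class $A$ of norm less than $\delta$ with $\Lambda_1+A$ rational. Multiply the divisor given by Lemma \ref{lem:member} by $1-2\delta$, and use \eqref{eq:plc}. We obtain an effective $\Delta\equiv(1-2\delta)(\Lambda_1+A)$ such that $\Nklt(U,\Delta)$ does not carry $R$. There is also an effective $G\equiv\Lambda_1+A$ with $\ord_EG\ge\mu$.

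Let $c$ be the least number for which $\Nklt(U,\Delta+cG)$ carries $R$. Then $0<c\le A_U(E)/\mu$, and $\Nlc(U,\Delta+cG)$ does not carry $R$. Let $V\ne U$ be minimal among the lc centers of $(U,\Delta+cG)$ which carry $R$. By the Ambro--Fujino vanishing theorem \cite[Theorem 6.3.5]{F17}, the union of $V$ and the non-lc locus is cut out in bounded degree. So $\deg V$ is bounded independently of $\delta$.

Subadjunction \cite[Theorem 1.1]{FH23} expresses the restriction of $K_U+\Delta+cG$ to the normalization $\widetilde V$ as a generalized pair. This pair is generalized klt outside the inverse image of a closed set $B\subset V$, the union of $V\cap\Nlc$ and the lc centers properly contained in $V$. By minimality, $B$ does not carry $R$. Absorbing the nef part into a small multiple of a fixed ample divisor $H$, we get an effective $\Delta_V$ with
\[K_{\widetilde V}+\Delta_V\sim_\Q(K_U+\Delta+cG+\delta H)|_{\widetilde V},\]
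such that $(\widetilde V,\Delta_V)$ is klt outside the inverse image of $B$.

\textbf{Step 3.} Reduce these objects, together with a log resolution, and let $\delta=\delta(s)\to0$ by the diagonal argument. The resulting subvarieties of $U_s$ have bounded degree. So they are the reductions of a single subvariety $V\subsetneq U$.

Let $U'\to\widetilde V$ be a relative minimal model of a resolution, and let $g\colon U'\to U$ be the induced map. Since $K_{U'}$ is semiample over $\widetilde V$, the negativity lemma shows that the crepant pullbacks $\Delta'_s$ to $U'_s$ of the boundaries from Step 2 are effective. With $\bar c=\lim_sc$ we have
\[\Delta'_s\to\Lambda':=g^*\bigl(K_U+(1+\bar c)\Lambda_1\bigr)-K_{U'}.\]
Choose an extremal ray $R'_s$ of $\NE(U'_s)$ mapping onto $R_s$. Let $B'_s$ be the inverse image of the closed set from Step 2. Then $R'_s\not\subset\NE(B'_s)$, and both $g^*L$ and $K_{U'}+\Lambda'$ are negative on $R'_s$. This is a bad datum of smaller dimension, a contradiction.
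\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:semiample}]
Choose the ultrafilter on the set of globally $F$-regular reductions, and put $D=-(K_Y+S)$. By Proposition \ref{prop:nef} and Lemma \ref{lem:bpf}, there are $s$ and $m>0$ such that $mD$ is Cartier on a flat model and $mD_s$ is globally generated. By (F3), $H^1(Y_s,mD_s)=0$. So the sections of $mD_s$ lift, and they generate $\OO_Y(mD)$.
\end{proof}

\section{Divisors of small potential log discrepancy}\label{sec:small}

In this section and the next, {\it $X$ is a $\Q$-factorial klt projective variety of dimension $n$ which is potentially lc}, and $H$ is ample on $X$. A prime divisor $E$ over $X$ is {\it small} if $a(E)<\epsilon$.

For each rational $t>0$ there is an effective $\Gamma_t\sim_\Q-K_X+tH$ such that $(X,\Gamma_t)$ is klt and $A_{X,\Gamma_t}\ge a/2$. To find it, take a convex combination of the divisor of Lemma \ref{lem:member} and, with small weight, a general $\Q$-member of an ample class $-K_X+lH$. By the definition of $\sigma_v$,
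\begin{equation}\label{eq:Gamma}
\limsup_{t\to0}A_{X,\Gamma_t}(v)\le a(v).
\end{equation}
Thus Lemma \ref{lem:extract} applies to every finite set $\cS$ of small divisors. It gives a pair $(Y,S)$ and a function $b=b_\cS$. Our goal is the following.

\begin{proposition}\label{prop:dom}
There are a finite set $\cS$ of small divisors and a constant $C\ge1$ with $b_\cS\le Ca$.
\end{proposition}

Fix $\cS$ for the moment. Denote the crepant pullback of $\Gamma_t$ to $Y$ again by $\Gamma_t$. For rational $0<\lambda\le1$, put
\[\Theta_{t,\lambda}=(1+\lambda)\Gamma_t-\lambda S,\qquad\text{so that}\qquad A_{Y,\Theta_{t,\lambda}}=(1+\lambda)A_{X,\Gamma_t}-\lambda b.\]
For small $t$ this divisor is effective, and its coefficients along $S$ exceed $1-2\epsilon$.

Consider the closure of the union of the centers on $Y$ of all $v$ with $b(v)>Ca(v)$. It decreases with $C$, so it equals a fixed closed set $Z_\cS\subset Y$ for $C\gg0$. For some $\lambda_0>0$, the pairs $(Y,\Theta_{t,\lambda})$ with $\lambda\le\lambda_0$ are klt outside $Z_\cS$.

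\begin{lemma}\label{lem:loj}
\mbox{}
\begin{enumerate}
\item There is $C$ with $b(v)\le C\bigl(a(v)+v(I_{Z_\cS})\bigr)$ for all $v$.
\item For fixed $\lambda$ and all small $t$, we have $Z_\cS\subset\Nklt(Y,\Theta_{t,\lambda})$.
\end{enumerate}
\end{lemma}

\begin{proof}
The classes of the $\Theta_{t,\lambda}$ are bounded. So there is a line bundle $M$ such that all the sheaves $\cJ(Y,\Theta_{t,\lambda})\otimes M$ are globally generated.

(1) The ideals $\cJ(Y,\Theta_{t,\lambda_0})$ lie in a bounded family and are trivial outside $Z_\cS$. Hence they contain $I_{Z_\cS}^l$ for a fixed $l$. Thus $l\,v(I_{Z_\cS})+A_{Y,\Theta_{t,\lambda_0}}(v)\ge0$. Let $t\to0$ and use \eqref{eq:Gamma}.

(2) Choose finitely many $v$ with $\lambda b(v)>(1+\lambda)a(v)$, such that every section of $M$ vanishing on their centers vanishes on $Z_\cS$. For small $t$ they are non-klt places of $\Theta_{t,\lambda}$, by \eqref{eq:Gamma}.
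\end{proof}

Let $(W,\Sigma)$ be a log smooth model over an open subset of $X$, with $\Sigma$ containing the exceptional divisors. Let $\zeta$ be the generic point of a stratum of codimension $r$. For $u\in\Q_{\ge0}^r$, let $v_u$ be the monomial valuation at $\zeta$ with weights $u$.

\begin{lemma}\label{lem:lip}
The function $u\mapsto a(v_u)$ is homogeneous, convex and Lipschitz. The Lipschitz constant is uniform when $(W,\Sigma)\to X$ varies in a bounded family. The same holds for bounded families of models over a fixed subfield $K$ of $\CC(X)$ containing $\CC$.
\end{lemma}

\begin{proof}
The function $A_X(v_u)$ is linear, and $v_u(G)$ is concave for effective $G$. So it suffices to bound the Lipschitz constant of $v_u(G)$ linearly in $\deg G$. The multiplicities of $G$ along the components of $\Sigma$ are bounded in this way. Hence we may treat one other prime component, with local equation $g$ at $\zeta$.

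Choose a rational map $y$ from $W$ to affine space, \'etale at $\zeta$, whose first $r$ coordinates define $\Sigma$. The image of $\{g=0\}$ has an equation $P$ whose degree is bounded linearly in the degree of the component. Write $P(y)=gg'$ at $\zeta$. Both $v_u(g)$ and $v_u(g')$ are nondecreasing in each $u_j$, and their sum has partial slopes at most $\deg P$. This gives the bound. All the choices can be made uniformly in bounded families, over any field of characteristic $0$.
\end{proof}

\begin{lemma}\label{lem:newsmall}
Let $\xi$ be a generic point of $Z_\cS$, and let $\epsilon'>0$. There is a prime divisor $E$, whose center on $Y$ contains $\xi$, with $a(E)<\epsilon'$ and $b(E)>0$.
\end{lemma}

\begin{proof}
\textbf{Step 1.} Take lc thresholds at $\xi$ in the parameter $\lambda$. By Lemma \ref{lem:loj} (2) there are $t_i$ and $\lambda_i\to0$ such that $(Y,\Theta_{t_i,\lambda_i})$ is lc near $\xi$ and has an lc place $E_i$ whose center contains $\xi$. This center lies in $Z_\cS$, so its generic point is $\xi$. From $(1+\lambda_i)A_{X,\Gamma_{t_i}}(E_i)=\lambda_ib(E_i)$ we get
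\[b(E_i)>0,\qquad a(E_i)/b(E_i)\to0.\]
By Lemma \ref{lem:loj} (1), there is an integer $l$ with $b(E_i)\le l\ord_{E_i}\fm_\xi$ for large $i$.

\textbf{Step 2.} Let $N$ be a multiple of $N_0$ and of the Cartier index of $K_Y+S$. Apply Lemma \ref{lem:extract} (2) on $Y$ near $\xi$, to $E_i$ and the components of $S$. We get $f_i\in\OO_{Y,\xi}$ such that $(Y,S+\frac1N\dv f_i)$ is lc at $\xi$ and has $E_i$ as an lc place. Both properties persist if $f_i$ is replaced by a general combination of generators of $(f_i)+\fm_\xi^{Nl}$.

Choose a subfield $K\subset\OO_{Y,\xi}$ over which the residue field is finite. Then $\OO_{Y,\xi}$ is the local ring of a closed point of a $K$-variety. By the previous paragraph, we may take all the $f_i$ in one finite-dimensional $K$-vector space. So these pairs have log resolutions in a bounded family over $K$. On them, $\ord_{E_i}$ is a monomial valuation at a stratum, of some codimension $r\le n$.

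\textbf{Step 3.} On the corresponding cone, $b(v_u)=\sum b_ju_j$ with $0\le b_j\le M$, and $a(v_u)$ is $M$-Lipschitz for the sup norm. Here $M$ is independent of $i$. Let $x$ be the weight vector of $E_i$. Choose $j$ maximizing $b_jx_j$, and rescale $x$ so that $x_j=1$. Then $b_j>0$ and $b(v_x)\le nM$, so $a(v_x)\to0$ as $i\to\infty$.

Fix an integer $Q>2M/\epsilon'+1$. By Dirichlet's theorem there are $1\le k\le Q^n$ and $u\in\Z^r_{\ge0}$ with $\|kx-u\|\le1/Q$. Then $u_j=k$, so $b(v_u)>0$. Also $a(v_u)\le Q^na(v_x)+M/Q<\epsilon'$ for large $i$. The valuation $v_u$ is a positive integral multiple of the required $\ord_E$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:dom}]
The image $Z\subset X$ of $Z_\cS$ does not grow when $\cS$ is enlarged. Choose $\cS$ with $Z$ minimal, and suppose that $Z$ has a generic point $\eta$. Let $\mathcal T$ be the set of small divisors whose center on $X$ has generic point $\eta$.

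By Lemma \ref{lem:loj} (1), there is an integer $l$ with $b_\cS(E)\le l\ord_E\fm_\eta$ for all $E\in\mathcal T$. Let $N$ be a multiple of $N_0$ and of the Cartier index of $K_X$. By \eqref{eq:ideal}, for every finite $\cS'\subset\mathcal T$ we have
\[\fm_\eta^{Nl}\,\fa_{\cS,N}\subset\fa_{\cS\cup\cS',N}\subset\fa_{\cS,N}\quad\text{in }\OO_{X,\eta}.\]
The quotient of the outer terms has finite length, so there is a smallest ideal among the middle terms. Apply Lemma \ref{lem:extract} (2) to the corresponding set $\cS\cup\cS'$. We obtain $f$ in this smallest ideal such that $(X,\frac1N\dv f)$ is lc at $\eta$. Every member of $\mathcal T$ is then an lc place of this one pair. Hence it is monomial on one fixed log resolution.

Apply Lemmas \ref{lem:lip} and \ref{lem:lattice} to the finitely many cones of that resolution. We find a finite set $\cS''$ of small divisors such that each member of $\mathcal T$ is a nonnegative combination, within one cone, of members of $\cS''$. By \eqref{eq:ideal}, the function $b'=b_{\cS\cup\cS''}\ge0$ is convex on each cone. It vanishes on $\cS''$, and therefore on $\mathcal T$.

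If the center of $E$ strictly contains the closure of $\eta$, then $b_\cS(E)\le Ca(E)$. The values of $b_\cS$ on prime divisors are discrete. So there is $0<\epsilon'\le\epsilon$ such that $b'(E)=b_\cS(E)=0$ for all such $E$ with $a(E)<\epsilon'$.

Thus $b'(E)=0$ whenever $a(E)<\epsilon'$ and the center of $E$ contains $\eta$. By Lemma \ref{lem:newsmall}, no generic point of $Z_{\cS\cup\cS''}$ lies over $\eta$. This contradicts the minimality of $Z$. Hence $Z=\emptyset$.
\end{proof}

\section{The anticanonical MMP; Proof of Proposition \ref{prop:model}}\label{sec:mmp}

Termination will come from the following local statement.

\begin{lemma}\label{lem:flag}
Let $(V,B)$ be an affine klt pair of dimension $d=n+1\ge2$, with a $\Gm$-action that has a fixed point. For every $\theta\in\Q$ there is an invariant divisorial valuation $w$, centered on $V$, such that
\[A_{V,B}(w)\le C(d),\qquad w(f)\equiv m\theta\pmod\Z\]
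for all nonzero semi-invariant rational functions $f$ of weight $m$.
\end{lemma}

\begin{proof}
Let $V_0$ be an equivariant small $\Q$-factorialization. For $0\le k\le d$ we construct an equivariant projective birational morphism $V_k\to V_0$, with $V_k$ $\Q$-factorial klt, and a fixed point $y_k\in V_k$, such that:
\begin{itemize}
\item there are $k$ exceptional divisors $E_1,\dots,E_k$, all passing through $y_k$;
\item $(V_k,\sum E_j)$ is lc near $y_k$;
\item $A_{V_0}(E_j)\le C_k$, where $C_k$ depends only on $d$ and $\epsilon$.
\end{itemize}
The point $y_0$ exists by Borel's fixed point theorem. Suppose that $V_k$ is constructed for some $k<d$, and put $T=\sum E_j$.

\textbf{Step 1.} Let $(\widetilde V,\widetilde y)$ be the index one cover of $K_{V_k}$ at $y_k$, with maximal ideal $\fm$. Its log discrepancies are positive integers. Let $c\le d$ be the lc threshold of $\fm$ with respect to $(\widetilde V,(1-\epsilon)T)$, and let $v$ compute it. Since $v(T)\le A_{\widetilde V}(v)$, we have $\epsilon A_{\widetilde V}(v)\le d\,v(\fm)$.

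Take $\delta$ from Theorem \ref{thm:cartier}, fix a positive rational $\eta<\min(\epsilon,\epsilon\delta/d)$, and put
\[\Theta=(1-\eta)\bigl((1-\epsilon)T+c\,\fm\bigr).\]
Then $A_{\widetilde V,\Theta}\ge\eta A_{\widetilde V}$, while $A_{\widetilde V,\Theta}(v)=\eta A_{\widetilde V}(v)<\delta v(\fm)$. Apply Theorem \ref{thm:cartier}, after replacing $\fm$ by an average of general members. It shows that $(\widetilde V,\Theta)$ is not $\epsilon$-lc.

So some prime divisor $\widetilde E$ has $A_{\widetilde V,\Theta}(\widetilde E)<\epsilon$, and hence $A_{\widetilde V}(\widetilde E)<\epsilon/\eta$. Its center is $\widetilde y$, because for other centers $A_{\widetilde V,\Theta}\ge\epsilon A_{\widetilde V}\ge\epsilon$.

\textbf{Step 2.} The pair $(\widetilde V,\Theta)$ descends to a klt pair on $V_k$ near $y_k$, whose boundary involves an ideal with rational exponent. This pair is canonically attached to $(V_k,T,y_k)$. The divisor $E$ over $V_k$ induced by $\widetilde E$ satisfies the same two upper bounds. A klt pair has only finitely many divisors of log discrepancy less than $1$, so $E$ is $\Gm$-invariant.

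Let $V_{k+1}\to V_k$ be the extraction of $E$. It is equivariant, and it is an isomorphism away from $y_k$. The crepant boundary has coefficients greater than $1-2\epsilon$ along $E$ and the transform of $T$. By (G1), their sum is lc near $E$. Since $\ord_ET\le A_{V_k}(E)$, we have $A_{V_0}(E)\le(1+C_k)\epsilon/\eta$.

A component of $E_1\cap\dots\cap E_k$ through $y_k$ is invariant and has dimension at least $d-k>0$. Its strict transform meets the projective variety $E$. Borel's theorem gives a fixed point $y_{k+1}$ in this intersection. This completes the induction.

\textbf{Step 3.} Near $y_d$, write $rE_j=\dv s_j$ with $s_j$ semi-invariant. Adjoin the functions $z_j=s_j^{1/r}$ and normalize. This cover is quasi-\'etale. A finite cover of $\Gm$ acts on it, and $z_j$ has some rational weight $\xi_j$. At a point over $y_d$, the $d$ Cartier divisors $\dv z_j$ form an lc boundary. Hence the cover is smooth there and the $z_j$ are local coordinates; see \cite[Proposition 34]{dFKX17}.

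Choose $x_j\in(0,1]$ with $x_j\equiv\theta\xi_j\pmod\Z$. Let $w$ be the restriction to $\CC(V)$ of the monomial valuation with $w(z_j)=x_j$. All monomials in the expansion of a regular semi-invariant of weight $m$ have weight $m$, which gives the congruence. Finally, $A_{V,B}(w)\le A_{V_0}(w)=\sum x_jA_{V_0}(E_j)\le dC_d$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:model}]
Take $(Y,S)$ with $b\le Ca$ from Proposition \ref{prop:dom}. Put $D=-(K_Y+S)$ and $\lambda=1/(4C)$, where we may assume $C$ rational. Then
\[K_Y+\Theta_{t,\lambda}\sim_\Q\lambda D+(1+\lambda)tH,\qquad A_{Y,\Theta_{t,\lambda}}\ge\tfrac12A_{X,\Gamma_t}\ge\lambda b.\]
Let $H_Y$ be ample on $Y$. For each rational $\tau>0$, take $t\ll\tau$ and add a general ample $\Q$-divisor. This gives a klt pair $(Y,\Delta_\tau)$ with $\Delta_\tau$ big and
\begin{equation}\label{eq:Delta}
K_Y+\Delta_\tau\sim_\Q\lambda(D+\tau H_Y),\qquad A_{Y,\Delta_\tau}\ge\lambda b/2.
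\end{equation}
So we can run a $D$-MMP $Y=Y_0\dashrightarrow Y_1\dashrightarrow\cdots$ with scaling of $H_Y$. All the $Y_i$ are $\Q$-factorial klt. If the MMP is infinite, its scaling numbers $\tau_i\in\Q$ tend to $0$.

\textbf{Step 1.} {\it Each $(Y_i,S_i)$ is lc, and no Mori fiber space occurs.}
For small $t$, the transform of $\Gamma_t$ on $Y_i$ is at least $(1-\epsilon)S_i$. Since $K_Y+\Gamma_t\sim_\Q tH$, its log discrepancy at a fixed $v$ is $A_{X,\Gamma_t}(v)+O(t)$. Letting $t\to0$ shows that $(Y_i,(1-\epsilon)S_i)$ is lc, and (G1) applies.

On a general fiber of a $D$-negative Mori fiber space, $K+S$ would be ample. The same limit shows that $K+(1-\epsilon)S$ would be anti-nef there. This contradicts (G2).

It remains to exclude an infinite sequence of flips, so assume that there is one. Then $D$ is pseudo-effective. Put
\[\alpha_i(v)=v(D)-v(D_i)=b(v)-A_{Y_i,S_i}(v),\qquad\varphi_\tau(v)=\sigma_v(D+\tau H_Y).\]
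By the negativity lemma and Step 1,
\begin{equation}\label{eq:sandwich}
\varphi_{\tau_i}\le\alpha_i\le\alpha_{i+1}\le\varphi_0=\lim_{\tau\to0}\varphi_\tau\le b.
\end{equation}

\textbf{Step 2.} {\it For each flip $Y_i\to Z\leftarrow Y_{i+1}$ and each $\theta\in\Q$, there are a $\Z$-valued divisorial valuation $v$ and a number $\gamma$ such that}
\begin{equation}\label{eq:cross}
b(v)\le C_1,\qquad\alpha_i(v)\le\gamma\le\alpha_{i+1}(v),\qquad\gamma\equiv v(D)-\theta\pmod\Z,
\end{equation}
{\it where $C_1$ is independent of $i$ and $\theta$.}

The boundary $\Delta_{\tau_i}$ descends to a klt pair $(Z,\Delta_Z)$, and $A_{Z,\Delta_Z}\ge\lambda b/2$ by \eqref{eq:Delta}. Shrink $Z$ to an affine neighborhood of a closed point at which the transform $D_Z$ is not $\Q$-Cartier. Put
\[V=\Spec\bigoplus_{m\in\Z}H^0(Z,mD_Z)\,u^m.\]
This is a normal variety with a $\Gm$-action, and it has a fixed point over the chosen point. Outside codimension two it is a $\Gm$-torsor over the smooth locus of $Z$.

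Let $B$ be the pullback of $\Delta_Z$. An invariant valuation $w$ is monomial in $u$ over its restriction $v$ to $\CC(Z)$, so $A_{V,B}(w)=A_{Z,\Delta_Z}(v)$. If $w$ is centered on $V$, then
\[v(D_{i+1})\le w(u)\le v(D_i),\]
because $D_{i+1}$ and $-D_i$ are ample over $Z$. In particular, $v$ is nontrivial if $w$ is. Hence $(V,B)$ is klt. Take $w$ from Lemma \ref{lem:flag} and put $\gamma=v(D)-w(u)$. This proves \eqref{eq:cross}.

\textbf{Step 3.} Let $W\to Y$ be a log resolution of $(Y,S)$, and let $\Sigma$ be the sum of the divisors on $W$ with $b=0$. Then $A_{W,\Sigma}\le C_2b$ for some $C_2$. For $\tau=1/j$ we have $\varphi_\tau(v)=v(\fb_\tau)/m_\tau$, where $\fb_\tau$ is the base ideal on $W$ of a suitable multiple $m_\tau(D+\tau H_Y)$.

Fix $k\ge1$. The ideals $\cJ\bigl(W,(1-\tau)\Sigma,\fb_\tau^{k/m_\tau}\bigr)$ decrease as $j\to\infty$. They are globally generated after twisting by one line bundle, so they stabilize to an ideal $J_k$. Consequently
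\begin{equation}\label{eq:Jk}
k\varphi_0(v)\le v(J_k)+A_{W,\Sigma}(v).
\end{equation}
Choose a countable algebraically closed field $k_0$ over which $W$, $\Sigma$ and all the ideals $\fb_\tau$, $J_k$ are defined.

Let $\theta$ be any real number. Apply Step 2 to the successive flips, with rational numbers $\theta_i\to\theta$, to get $v_i$ and $\gamma_i$. After passing to a subsequence, the limit $w(f)=\lim v_i(f)\in\Z\cup\{\pm\infty\}$ exists for every nonzero $f\in k_0(W)$. The functions with $w\ge0$ form a valuation ring. Let $\xi$ be its center on the $k_0$-model of $W$.

\textbf{Step 4.} {\it There are only countably many possibilities for $w$ as a function on ideals.}
Let $\Sigma'$ be the sum of the components of $\Sigma$ on which $w=\infty$. Let $T$ be the component of their intersection through $\xi$, with $T=W$ if $\Sigma'=0$. The numbers
\[A_{W,\Sigma'}(v_i)=A_{W,\Sigma}(v_i)+v_i(\Sigma-\Sigma')\]
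are nonnegative and bounded.

Suppose that $\xi$ has codimension $c\ge2$ in $T$. Lift regular parameters of $\OO_{T,\xi}$ to functions $x_1,\dots,x_c$ on $W$, and blow up $(x_1,\dots,x_c)$ near $\xi$. The pullback of $\Sigma'$ stays reduced with simple normal crossings, and $T$ is replaced by its blow-up. For large $i$, the log discrepancy of $v_i$ drops by $(c-1)\min_jv_i(x_j)\ge1$. So after finitely many steps the center has codimension at most one in the transform of $T$. If it is a divisor $x=0$, then $w(x)<\infty$, again because the log discrepancies are bounded.

Hence $w(\fa)$ is the value on $\fa\cdot\OO_T$ of a $\Z$-valued divisorial or trivial valuation of $k_0(T)$. There are countably many of these.

\textbf{Step 5.} Put $\varphi(w)=\sup_\tau w(\fb_\tau)/m_\tau$, which is at most $C_1$ by \eqref{eq:sandwich}. In particular $\fb_\tau\cdot\OO_T\neq0$. We claim that $\gamma_i\to\varphi(w)$.

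For fixed $\tau$ and large $i$ we have $\gamma_i\ge\varphi_\tau(v_i)$, so $\liminf\gamma_i\ge\varphi(w)$. For the opposite bound, apply the restriction theorem successively to the components of $\Sigma'$. For small $\tau$ it gives
\[J_k\cdot\OO_T\supseteq\OO_T(\Sigma'-\Sigma)\cdot\cJ\bigl(T,(\fb_\tau\cdot\OO_T)^{k/m_\tau}\bigr).\]
By subadditivity on $T$, we get $w(J_k)\le w(\Sigma-\Sigma')+k\varphi(w)$. Together with \eqref{eq:sandwich} and \eqref{eq:Jk}, this yields
\[\limsup\gamma_i\le\varphi(w)+\frac{w(\Sigma-\Sigma')+C_1C_2}{k}.\]
Letting $k\to\infty$ proves the claim.

Let $rD$ be Cartier on $Y$. By \eqref{eq:cross}, $r\theta+r\varphi(w)\in\Z$. By Step 4, only countably many real numbers $\theta$ can satisfy such a relation. But $\theta$ was arbitrary. So the MMP terminates, and its last model is the required pair $(Y',S')$.
\end{proof}

\section{Construction of the boundary; Proofs of Theorems \ref{thm:main} and \ref{thm:fano}}\label{sec:proofs}

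Choose the ultrafilter on the set of points $s$ where $X_s$ is globally $F$-regular.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $X'\to X$ be a relative minimal model of a resolution. Then $X'$ is $\Q$-factorial and terminal, and $K_{X'}$ is semiample over $X$. By the negativity lemma, the boundaries of (F1) have effective crepant pullbacks to $X'_s$. By (F2), $X'_s$ is globally $F$-regular for almost all $s$. Calabi-Yau type descends under birational morphisms, so we may replace $X$ by $X'$.

Let $\Delta_s$ be as in (F1), and let $E$ be a prime divisor over $X$. Add to $\Delta_s$ an effective divisor, $\Q$-linearly equivalent to $-(K_{X_s}+\Delta_s)$, which does not contain the center of $E_s$. Lemma \ref{lem:limit} then shows that $-K_X$ is pseudo-effective and that
\begin{equation}\label{eq:final}
\sigma_E(-K_X)\le\lim_s\ord_E\Delta_s\le A_X(E).
\end{equation}
Thus $X$ is potentially lc. Take $(Y,S)$ and $(Y',S')$ from Proposition \ref{prop:model}.

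By \eqref{eq:final}, each component $E$ of $S$ satisfies $\lim_sA_{X_s,\Delta_s}(E)\le a(E)<1$. So the crepant pullback of $\Delta_s$ to $Y_s$ is effective for almost all $s$. By (F2), $Y_s$ and $Y'_s$ are globally $F$-regular. Proposition \ref{prop:semiample} shows that $-(K_{Y'}+S')$ is semiample.

For a general effective $G\sim_\Q-(K_{Y'}+S')$, the pair $(Y',S'+G)$ is lc and $K_{Y'}+S'+G\sim_\Q0$. Since $Y\dashrightarrow Y'$ is a $-(K_Y+S)$-MMP, the crepant transform of this boundary on $Y$ is at least $S$. Its pushforward $\Delta$ to $X$ is therefore effective. The pair $(X,\Delta)$ is lc and $K_X+\Delta\sim_\Q0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:fano}]
Let $\pi\colon X'\to X$ be as above. Then $-K_{X'}=\pi^*(-K_X)+B$ with $B$ effective and exceptional. Passing from $X$ to $X'$ increases both $A(v)$ and $\sigma_v(-K)$ by $v(B)$. So $X$ and $X'$ have the same function $a$, and $X$ is potentially lc.

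If $X$ is of Fano type, it carries a klt pair with $K_X+\Delta\sim_\Q0$. Then $a\ge A_{X,\Delta}$, so $X$ is potentially klt.

Conversely, suppose that $X$ is potentially klt, and take $\epsilon<\inf_Ea(E)$. In the previous proof we then have $Y=X'$ and $S=0$. For almost all $s$, the divisor $-K_{Y'_s}$ is nef by Proposition \ref{prop:nef} and big by (F1). Hence $(-K_{Y'})^n>0$. So $-K_{Y'}$ is nef and big, and $-K_X$ is big. Since $Y'$ is klt, the pair $(X,\Delta)$ constructed above can be chosen klt.

Write $-K_X\sim_\Q A+P$ with $A$ ample and $P$ effective. For small rational $\eta>0$, the pair $(X,(1-\eta)\Delta+\eta P)$ is klt, and its log canonical divisor is $\Q$-linearly equivalent to $-\eta A$. So $X$ is of Fano type.
\end{proof}

\appendix
\section{Lattice points of small value}\label{app}

\begin{lemma}\label{lem:lattice}
Let $g\colon\R^r_{\ge0}\to\R_{\ge0}$ be homogeneous, convex and Lipschitz, and let $0<\epsilon<1$. Then the convex cone generated by $\mathcal P=\{u\in\Z^r_{\ge0}\mid g(u)<\epsilon\}$ is generated by a finite subset of $\mathcal P$.
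\end{lemma}

\begin{proof}
Extend $g$ to $\R^r$ by $g(x)=\inf_{y\in\R^r_{\ge0}}\bigl(g(y)+M\|x-y\|_1\bigr)$, with $M\ge1$ large. No new lattice point has value less than $\epsilon$. So it suffices to treat a nonnegative homogeneous convex function on $\R^r$. We use induction on $r$, the case $r=0$ being trivial.

Let $x$ be a unit vector with $g(x)=0$, and let $V$ be the smallest rational subspace containing $x$. By Kronecker's theorem, for each $y\in V$ there are lattice points of $V$ arbitrarily close to the half-line $y+\R_{\ge0}x$. Moreover, adding a nonnegative multiple of $x$ does not increase $g$. This has two consequences.

First, define $\bar g(z)=\inf_{y\in V}g(z+y)$ on $\R^r/V$. Then $\mathcal P$ maps onto the set of lattice points with $\bar g<\epsilon$. By induction, some finite subset $\mathcal F_x\subset\mathcal P$ generates the image of the cone of $\mathcal P$ in $\R^r/V$.

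Second, $x$ lies in the interior, relative to $V$, of the cone of $\mathcal P\cap V$. Otherwise some nonzero linear form $\ell$ on $V$ is nonnegative on $\mathcal P\cap V$ and has $\ell(x)\le0$. A small $y$ with $\ell(y)<0$ then gives a contradiction. Enlarge $\mathcal F_x$ so that $x$ is interior to the cone of $\mathcal F_x\cap V$.

The cone of $\mathcal F_x$ now contains every point of $\mathcal P$ in a conical neighborhood of $x$. Finitely many such neighborhoods cover the zeros of $g$ on the unit sphere. Outside them $g(u)\ge c\|u\|$ for some $c>0$, so only finitely many points of $\mathcal P$ remain.
\end{proof}

\begin{thebibliography}{99}
\bibitem{AL03} I. Aberbach and G. Leuschke, The $F$-signature and strong $F$-regularity, Math. Res. Lett. {\bf 10} (2003).
\bibitem{AA26} R. Ajit and D. Apsley, Uniform positivity of the $F$-signature and pure descent of klt singularities, arXiv:2611.26163.
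\bibitem{B19} C. Birkar, Anti-pluricanonical systems on Fano varieties, Ann. of Math. {\bf 190} (2019).
\bibitem{B21} C. Birkar, Singularities of linear systems and boundedness of Fano varieties, Ann. of Math. {\bf 193} (2021).
\bibitem{BCHM} C. Birkar, P. Cascini, C. Hacon and J. McKernan, Existence of minimal models for varieties of log general type, J. Amer. Math. Soc. {\bf 23} (2010).
\bibitem{BLX22} H. Blum, Y. Liu and C. Xu, Openness of K-semistability for Fano varieties, Duke Math. J. {\bf 171} (2022).
\bibitem{BDPP} S. Boucksom, J.-P. Demailly, M. P\u aun and T. Peternell, The pseudo-effective cone of a compact K\"ahler manifold and varieties of negative Kodaira dimension, J. Algebraic Geom. {\bf 22} (2013).
\bibitem{BG17} A. Broustet and Y. Gongyo, Remarks on log Calabi-Yau structure of varieties admitting polarized endomorphisms, Taiwanese J. Math. {\bf 21} (2017).
\bibitem{CTX15} P. Cascini, H. Tanaka and C. Xu, On base point freeness in positive characteristic, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 48} (2015).
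\bibitem{CZ25} W. Chang and D.-Q. Zhang, Log Calabi-Yau structure of algebraic varieties admitting a polarized endomorphism, arXiv preprint, September 2025.
\bibitem{CJL26} S. R. Choi, S. Jang and D.-W. Lee, Admissible extremal rays and the anticanonical minimal model program, arXiv:2611.04145.
\bibitem{CP16} S. R. Choi and J. Park, Potentially non-klt locus and its applications, Math. Ann. {\bf 366} (2016).
\bibitem{dFKX17} T. de Fernex, J. Koll\'ar and C. Xu, The dual complex of singularities, Adv. Stud. Pure Math. {\bf 74} (2017).
\bibitem{DS84} L. van den Dries and K. Schmidt, Bounds in the theory of polynomial rings over fields. A nonstandard approach, Invent. Math. {\bf 76} (1984).
\bibitem{EB26} Effective boundedness of Fano varieties from global $F$-signature, arXiv:2612.27458.
\bibitem{F17} O. Fujino, {\it Foundations of the minimal model program}, MSJ Memoirs 35, 2017.
\bibitem{FH23} O. Fujino and K. Hashizume, Adjunction and inversion of adjunction, Nagoya Math. J. {\bf 249} (2023).
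\bibitem{GOST15} Y. Gongyo, S. Okawa, A. Sannai and S. Takagi, Characterization of varieties of Fano type via singularities of Cox rings, J. Algebraic Geom. {\bf 24} (2015).
\bibitem{GT16} Y. Gongyo and S. Takagi, Surfaces of globally $F$-regular and $F$-split type, Math. Ann. {\bf 364} (2016).
\bibitem{H04} C. Hacon, A derived category approach to generic vanishing, J. Reine Angew. Math. {\bf 575} (2004).
\bibitem{HMX14} C. Hacon, J. McKernan and C. Xu, ACC for log canonical thresholds, Ann. of Math. {\bf 180} (2014).
\bibitem{HW26} C. Hacon and P. Wang, Termination of the K\"ahler MMP with scaling, arXiv:2611.29683.
\bibitem{HP15} D. Hwang and J. Park, Characterization of log del Pezzo pairs via anticanonical models, Math. Z. {\bf 280} (2015).
\bibitem{J25} J. Jiao, The volume function is upper semicontinuous on families of divisors, arXiv:2504.16676.
\bibitem{K25} D. Kim, On volumes and the generic invariance of Fano type varieties, arXiv:2506.13603.
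\bibitem{K96} J. Koll\'ar, {\it Rational curves on algebraic varieties}, Springer, 1996.
\bibitem{L04} R. Lazarsfeld, {\it Positivity in algebraic geometry II}, Springer, 2004.
\bibitem{LM26} Y. Luo and S. Meng, Log Calabi--Yau structure for endomorphisms on $\mathbf P^n$, arXiv:2608.02114.
\bibitem{M22} I. Martin, The number of torsion divisors in a strongly $F$-regular ring is bounded by the reciprocal of $F$-signature, Comm. Algebra {\bf 50} (2022).
\bibitem{M13} M. Musta\c t\u a, The non-nef locus in positive characteristic, in {\it A celebration of algebraic geometry}, Clay Math. Proc. 18, 2013.
\bibitem{O17} S. Okawa, Surfaces of globally $F$-regular type are of Fano type, Tohoku Math. J. {\bf 69} (2017).
\bibitem{OA26a} OpenAI, Uniform Cartier sections for Fano type contractions, preprint, September 2026, github.com/openai/math.
\bibitem{OA26b} OpenAI, Minimal models and Mori fibre spaces for generalized log canonical $\Q$-pairs, preprint, September 2026, github.com/openai/math.
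\bibitem{SS10} K. Schwede and K. E. Smith, Globally $F$-regular and log Fano varieties, Adv. Math. {\bf 224} (2010).
\bibitem{Y26} S. Yoshikawa, Construction of log Calabi--Yau boundaries from int-amplified endomorphisms, arXiv:2610.09437.
\end{thebibliography}
\end{document}
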